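\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\title{The exponent $3/16$ for sup norms of weight two newforms in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $L^2$-normalised newform of weight two, level $N$ and trivial character has sup norm $O(N^\epsilon (N/Q)^{1/4})$, where $Q^4$ is the largest fourth power dividing $N$. In the depth aspect this is $N^{3/16+\epsilon}$, which is below both the local exponent $1/4$ and the exponent $5/24$ reached by amplification. The proof replaces the amplifier by the arithmetic Hodge index theorem, applied to the $p$-adic microlocal components of the newform.
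\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic newform of weight two on $\Gamma_0(N)$, and put $\phi(z) = \im(z) f(z)$. We scale $f$ so that $|\phi|^2$ has mean value $1$ on $\Gamma_0(N) \backslash \bH$. The sup norm problem in the level aspect asks for the size of $\| \phi \|_\infty$ as $N$ grows. It has been studied in parallel for Maass forms and for holomorphic forms of fixed weight.

For squarefree $N$ the basic bound is $N^{1/2+\epsilon}$ \cite{AU}. This was first improved by Blomer and Holowinsky \cite{BH}, then to $N^{1/3+\epsilon}$ by Harcos and Templier \cite{HT}, and to $N^{1/4+\epsilon}$ by Khayutin, Nelson and Steiner \cite{KNS}. For general $N = \prod p^{n_p}$, Marshall \cite{Ma} proved the local bound $N^\epsilon \prod p^{\lceil n_p/2 \rceil/2}$ on compact quotients, and suggested that global arguments should lower its exponent. When $N$ is a square this bound is $N^{1/4+\epsilon}$. Saha \cite{Sa} obtained the same exponent on $\Gamma_0(N) \backslash \bH$, and raised the problem of going below it. On compact quotients, Hu and Saha \cite{HS} proved the bound $N^{5/24+\epsilon}$ in the depth aspect, where $N$ is a growing power of a fixed prime.

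The exponent $5/24$ is the one that Iwaniec and Sarnak \cite{IS} obtained in terms of the Laplace eigenvalue. They observed that their method would give $3/16$ if one had a good lower bound for short sums of squares of Hecke eigenvalues. No such lower bound is known for a general form. Our main result reaches the exponent $3/16$ in the level aspect without any hypothesis.

\begin{theorem}
\label{main}
Let $f$ be a newform of weight two, level $N$ and trivial character, normalised as above. Let $Q$ be the largest integer with $Q^4 \mid N$. We have
\[
\| \phi \|_\infty \ll_\epsilon N^\epsilon (N/Q)^{1/4}.
\]
In particular, $\| \phi \|_\infty \ll_\epsilon N^{3/16+\epsilon}$ if $N$ is a fourth power, and $\| \phi \|_\infty \ll_{p,\epsilon} N^{3/16+\epsilon}$ if $N$ is a power of a prime $p$.
\end{theorem}

The supremum is over the whole surface, including the cuspidal regions. The bound may be written as $N^\epsilon \prod p^{\lceil 3n_p/4 \rceil/4}$, so its exponent at $p$ is smaller than that of the local bound whenever $n_p \neq 0,2$. One consequence is a uniform estimate for additive twists of the Hecke eigenvalues $\lambda(n)$ of $f$, normalised so that $|\lambda(p)| \le 2$.

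\begin{cor}
\label{wilton}
For $x \ge 1$ and $\alpha \in \R$, we have
\[
\sum_{n \le x} \lambda(n) e(n\alpha) \ll_\epsilon N^\epsilon (N/Q)^{1/4} x^{1/2} \log 2x.
\]
\end{cor}

In the depth aspect this gives cancellation once $x > N^{3/8+\epsilon}$, which is shorter than the square root of the conductor.

The global input to Theorem \ref{main} is the following inequality. Here $Y$ is the modular surface of full level $N$ with its hyperbolic probability measure $dm$, and $V$ is the space of holomorphic weight two forms on $Y$ that lie in the automorphic representation generated by $f$.

\begin{prop}
\label{energy}
Let $w \in V$ satisfy $\| w \|_2 = 1$, and let $u \in C_0^\infty(Y)$ be non-negative. We have
\[
\int_Y u |w|^2 dm \ll_\epsilon \| u \|_1 + N^\epsilon \| \nabla u \|_2.
\]
\end{prop}

Applied to the newform itself, this inequality only gives the exponent $1/4$. We gain more because it holds for every vector in $V$. Suppose that $N = Q^4$. We write the newform as a sum of about $Q$ orthogonal pieces of norm about $Q^{-1/2}$. Their absolute values at a given point are essentially $Q^{-1/2}$ times the values of a single function at $Q$ points of a surface whose volume is only about $Q^2$. Proposition \ref{energy} bounds the sum of the squares of these $Q$ values by $Q^{3/2}$, and so $|\phi| \ll Q^{3/4}$, up to $N^\epsilon$. In the cusps many of the $Q$ points are close together, but there only a few of the pieces are non-negligible, and these two effects balance.

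The pieces are variants of the $p$-adic microlocal lifts of Nelson \cite{Ne} and the minimal vectors of Hu, Nelson and Saha \cite{HNS}. They play the role that geodesic beams play for Laplace eigenfunctions, as in \cite{CG}. Proposition \ref{energy} is an application of the Hodge index theorem of Faltings and Hriljac, and we claim no originality for the principle behind it. Varying the metric on a N\'eron--Tate line bundle is the method of Szpiro, Ullmo and Zhang \cite{SUZ}. The relation between heights and Dirichlet energies of products of holomorphic differentials is due to Zhang \cite{Zh2}. Line bundles on a curve that come from extra endomorphisms of its Jacobian are also used in quadratic Chabauty \cite{BD}.

The proof needs the Jacobian of the modular curve, and the fact that the cusps give torsion points on it. It therefore says nothing about Maass forms, forms of higher weight, or compact Shimura curves. The implied constants are ineffective when $f$ has complex multiplication.

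\section{Notation}

We write $e(x) = e^{2\pi i x}$, and let $\tau$ and $\varphi$ be the divisor function and Euler's function. Implied constants depend only on $\epsilon$, whose value may change from line to line. Since $f \neq 0$, we have $N \ge 11$.

\subsection{Modular curves}

Let $K(N) \subset GL_2(\widehat\Z)$ be the principal congruence subgroup. Let $X/\Q$ be the compactified moduli space of elliptic curves with a basis of their $N$-torsion. It is a smooth projective curve, and is geometrically connected over its field of constants $\Q(\zeta_N)$. The complement of the cusps in $X(\C)$ is
\[
Y = GL_2(\Q)^+ \backslash \bH \times GL_2(\A_f) / K(N),
\]
which consists of $\varphi(N)$ copies of $\Gamma(N) \backslash \bH$. Let $\delta$ be the degree of $j : X(\C) \to \mathbb P^1(\C)$, so that $Y$ has hyperbolic area $\pi\delta/3 \ll N^4$. Norms on $Y$ are taken with respect to $dm$, and gradients with respect to the hyperbolic metric.

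\subsection{Newforms}

Let $\cS$ be the space of holomorphic weight two cusp forms of level $K(N)$, viewed as functions on $GL_2(\A)$. We identify it with $H^0(X,\Omega^1) \otimes \C$. If $w$ corresponds to the differential $\eta$, then $i\eta \wedge \ov\eta$ is a fixed multiple of $|w|^2 dm$. Let $\Pi$ be the automorphic representation generated by $f$, and let $V = \Pi \cap \cS \simeq \Pi_f^{K(N)}$.

For $w \in V$ and $z \in \bH$, let $w(z)$ be the value of $w$ at the element $\left(\begin{smallmatrix} \im z & \mathrm{Re}\, z \\ 0 & 1 \end{smallmatrix}\right)$ of $GL_2(\R)$. Then $w^\flat(z) = w(z)/\im z$ is a classical cusp form for $\Gamma(N)$, and
\begin{equation}
\label{slash}
w^\flat|_2 \gamma = (\Pi_f(\gamma^{-1}) w)^\flat, \qquad \gamma \in SL_2(\Z).
\end{equation}
We regard $\phi$ as the newvector in $V$.

\subsection{Congruence subgroups}
\label{cong}

Write $N = Q^4 R$, and put
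\[
[a,b,c,d] = \begin{pmatrix} a & b \\ Rc & d \end{pmatrix}.
\]
Let $\cO$ be the ring of such matrices with $a,b,c,d \in \widehat\Z$. Let $U = \cO^\times$, let $A \subset U$ be the diagonal subgroup, and let $U(m)$ be the kernel of $U \to (\cO/m\cO)^\times$. We have $K(N) \subset U(Q^2)$, and
\[
A\, U(Q^2) = \{ [a,b,c,d] \in U : Q^2 \mid b, \ Q^2 \mid c \}
\]
is the conjugate of $K_0(N)$ by $\diag(Q^2,1)$. This group fixes $\phi' = \Pi_f(\diag(Q^2,1))\phi$, and $\phi'(z) = \phi(z/Q^2)$.

Let $W \subset V$ be the space of vectors fixed by $U(Q^2)$. The map $1 + QZ \mapsto Z$ identifies $U(Q)/U(Q^2)$ with the abelian group $\cO/Q\cO$. We identify $\xi = (h,r,s) \in (\Z/Q\Z)^3$ with the linear form
\[
\xi([a,b,c,d]) = h(a-d) + rb + sc.
\]
As the centre acts trivially, $W$ is the orthogonal sum of the spaces $W_\xi$ on which $1+QZ \in U(Q)$ acts by $e(\xi(Z)/Q)$. The group $U$ acts on the forms $\xi$ by $(k\xi)(Z) = \xi(k^{-1}Zk)$, and $\Pi_f(k) W_\xi = W_{k\xi}$. In particular,
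\begin{equation}
\label{action}
\diag(t,1)(0,r,s) = (0,t^{-1}r,ts), \qquad [1,x,0,1](0,r,s) = (rx,\, r,\, s - Rrx^2).
\end{equation}
By a \emph{hyperbola} we mean a set $C = \{ (0,r,s) : rs = \Delta \}$ with $\Delta \in (\Z/Q\Z)^\times$. It is an $A$-orbit with $\varphi(Q)$ elements.

\subsection{Adelic line bundles}
\label{adelic}

We use Zhang's intersection theory of integrable adelic line bundles on $X$ \cite{Zh1}. Degrees are taken over $\Q$, and intersection numbers are not divided by the degree of any field. We write $c_1(\ov L)_v$ for the curvature measure of $\ov L$ at a place $v$ of $\Q$. It is a measure on $X(\C)$ if $v = \infty$, and on the Berkovich analytification of $X$ otherwise. We need the following facts.

\begin{enumerate}[(a)]

\item \label{NT}
Let $B/\Q$ be an abelian variety with a symmetric ample line bundle $\Theta$, and fix an isomorphism $[2]^*\Theta \simeq \Theta^{\otimes 4}$. There is a continuous semipositive adelic metric on $\Theta$ for which this is an isometry. The associated height is the N\'eron--Tate height, and the curvature form at infinity is translation invariant \cite[\S 2]{Zh1}.

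\item \label{nef}
If $\ov L$ is semipositive of positive degree and its height function is non-negative, then $\ov L^2 \ge 0$ \cite[Theorem 1.10]{Zh1}.

\item \label{hodge}
If $\ov D$ has degree zero, then $\ov D^2 \le 0$. This is the Hodge index theorem \cite{Fa, Hr}; see \cite{YZ} for adelic metrics.

\item \label{mahler}
If $\ov L$ and $\ov M$ are semipositive and $s$ is a nonzero section of $M$, then
\[
\ov L \cdot \ov M = h_{\ov L}(\mathrm{div}\, s) - \sum_v \int \log \| s \|_v \, c_1(\ov L)_v
\]
by \cite{CLT}. The measure $c_1(\ov L)_v$ depends locally on the metric. In particular, it vanishes on any open set on which $L$ has a nowhere vanishing section of constant norm \cite[\S 1.3]{CL}.

\item \label{arch}
Let $u$ be a smooth real function on $X(\C)$ that is invariant under complex conjugation, and let $\ov\cO(u)$ be the trivial bundle with $\| 1 \|_\infty = e^{-u}$. Then
\[
\ov\cO(u) \cdot \ov L = \int u \, c_1(\ov L)_\infty, \qquad \ov\cO(u)^2 = \int u \, \frac{i}{\pi} \partial \ov\partial u = -\frac{\delta}{6} \| \nabla u \|_2^2.
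\]

\end{enumerate}

\section{Proof of Theorem \ref{main}}

In this section we assume Proposition \ref{energy}. Write $\phi' = \sum_\xi \phi_\xi$ with $\phi_\xi \in W_\xi$, and define
\[
F(z,\xi) = \sum_w |w(z)|^2,
\]
where $w$ runs over an orthonormal basis of $W_\xi$. We have $|\phi_\xi(z)|^2 \le \| \phi_\xi \|_2^2 F(z,\xi)$.

Fix $z \in \bH$, and write $z = \sigma z_0$ with $\sigma \in SL_2(\Z)$ and $z_0$ in the standard fundamental domain. Let $\ell \mid R$ be the width of the cusp $\sigma\infty$ of $\Gamma_0(R)$, and put
\[
y = \im(z_0)/\ell, \qquad Z = \sigma \begin{pmatrix} 0 & \ell \\ 0 & 0 \end{pmatrix} \sigma^{-1} = [a,b,c,-a].
\]
The integers $a,b,c$ have no common factor, by the minimality of $\ell$. As $Z$ is nilpotent, it follows that
\begin{equation}
\label{primitive}
a^2 + Rbc = 0, \qquad (b,c) = 1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]

By Lemma \ref{decomp} below, the set of $\xi$ with $\phi_\xi \neq 0$ is a union of at most $\tau(N)$ hyperbolas. Let $C$ be one of them. It suffices to show that
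\[
\sum_{\xi \in C} \phi_\xi(z) \ll N^\epsilon (Q^3R)^{1/4}.
\]
For any subset $S \subset C$, Cauchy--Schwarz and Lemmas \ref{decomp} and \ref{mass} give
\begin{equation}
\label{CS}
\Big| \sum_{\xi \in S} \phi_\xi(z) \Big|^4 \le \Big( \frac{|S|}{\varphi(Q)} \sum_{\xi \in C} F(z,\xi) \Big)^2 \ll N^\epsilon |S|^2 R (Q+y).
\end{equation}
If $y \le 2Q$, we take $S = C$ and are done.

Suppose that $y > 2Q$. Let $\beta = \sigma \diag(\ell,1)$ and $g_\xi = \phi_\xi^\flat|_2 \beta$. Then $\beta^{-1}z$ has imaginary part $y$, and $|\phi_\xi(z)| = y |g_\xi(\beta^{-1}z)|$. Conjugation by $\beta$ takes translation by $Q$ to $1+QZ \in U(Q)$. By (\ref{slash}) we therefore have $g_\xi(z'+Q) = e(-\xi(Z)/Q) g_\xi(z')$, and so
\[
g_\xi(z') = \sum_{\substack{n \ge 1 \\ n \equiv -\xi(Z) \ (Q)}} b_n e(nz'/Q^2).
\]
As $\ell Q^2 \le N$, the map $\beta$ embeds the strip $0 < \mathrm{Re}\, z' < Q^2$, $\im z' > 1$ in $\Gamma(N) \backslash \bH$. The Euclidean integral of $|g_\xi|^2$ over this strip is thus $O(N^4)$, and Parseval's identity gives $b_n \ll N^2 n^{1/2} e^{2\pi n/Q^2}$.

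Put $L = N^\epsilon Q^2/y$. Let $S$ be the set of $\xi \in C$ for which $-\xi(Z)$ is congruent modulo $Q$ to an integer in $[1,L]$. If $\xi \in C \setminus S$, only terms with $ny/Q^2 > N^\epsilon$ occur in $g_\xi$. Since $y > 2$, we obtain
\[
\phi_\xi(z) \ll N^2 \sum_{n > L} n^{-2} (ny)^3 e^{-\pi ny/Q^2} \ll N^{-1}.
\]
These $\xi$ contribute $O(1)$ in total. Lemma \ref{count}(ii) gives $|S|^2 \ll N^\epsilon Q^3/y$, so the right hand side of (\ref{CS}) is $O(N^\epsilon Q^3 R)$, as required.
\end{proof}

\begin{lemma}
\label{decomp}
We have $\dim W \le \tau(N) Q \varphi(Q)$. The set $\Sigma = \{ \xi : \phi_\xi \neq 0 \}$ is a union of at most $\tau(N)$ hyperbolas. For $\xi \in \Sigma$ we have $\dim W_\xi \le \tau(N)$ and $\| \phi_\xi \|_2^2 \le 1/\varphi(Q)$.
\end{lemma}

\begin{proof}

The space $W$ is a sum of eigenspaces for $A\,U(Q^2)$, with characters $[a,b,c,d] \mapsto \chi(a/d)$, where $\chi$ runs over the $Q\varphi(Q)$ characters modulo $Q^2$. Extend $\chi$ to $\A_f^\times$. After twisting by $\chi^{-1} \circ \det$ the character becomes $\chi^{-2}(d)$. Undoing the conjugation by $\diag(Q^2,1)$ therefore embeds the $\chi$-eigenspace in the space of $K_1(N)$-fixed vectors of $\Pi_f \otimes \chi^{-1}$. By Casselman \cite{Ca}, the $K_1(p^n)$-fixed vectors in an irreducible generic representation of $GL_2(\Q_p)$ form a space of dimension at most $n+1$. This proves the first claim.

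Since $\phi'$ is fixed by $A \cap U(Q)$, every $\xi \in \Sigma$ has $h = 0$. Since it is fixed by $A$, we have $\Pi_f(t)\phi_\xi = \phi_{t\xi}$ for $t \in A$. Let $p \mid Q$, and consider the sum of the $\phi_\xi$ over those $\xi = (0,r,s)$ with $p \mid r$. It is fixed by $A\,U(Q^2)$, and by $[1,x,0,1]$ for $x \in p^{-1}Q^2\widehat\Z$. These generate the subgroup of $U$ defined by $p^{-1}Q^2 \mid b$ and $Q^2 \mid c$, which is conjugate to $K_0(N/p)$. As $f$ is new, the sum vanishes. The same argument with lower triangular matrices applies to $s$. Hence $r$ and $s$ are units for all $\xi \in \Sigma$. By (\ref{action}), $\Sigma$ is a union of hyperbolas, and $\| \phi_\xi \|_2$ is constant on each of them. This gives the bound for $\| \phi_\xi \|_2$.

Finally, (\ref{action}) shows that $(x,\xi) \mapsto [1,x,0,1]\xi$ is injective on $\Z/Q\Z \times \Sigma$. Therefore
\[
Q \sum_{\xi \in \Sigma} \dim W_\xi \le \dim W \le \tau(N) Q \varphi(Q).
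\]
As $\dim W_\xi$ is constant on each hyperbola, the remaining claims follow.
\end{proof}

\begin{lemma}
\label{mass}
If $C \subset \Sigma$ is a hyperbola, we have
\[
\sum_{\xi \in C} F(z,\xi) \ll N^\epsilon Q R^{1/2} (Q+y)^{1/2}.
\]
\end{lemma}

\begin{proof}

Choose $\xi_0 \in C$ and let $\Omega = U\xi_0$, so that $C \subset \Omega$ and $|\Omega| \le \dim W$. Let $\Gamma = \Gamma_0(R)/\{\pm 1\}$ and $Y_\Omega = \Gamma \backslash (\bH \times \Omega)$. We give $Y_\Omega$ the measure induced by hyperbolic area on $\bH$ and counting measure on $\Omega$. By Lemma \ref{decomp},
\[
\vol(Y_\Omega) = |\Omega| \vol(\Gamma \backslash \bH) \ll N^\epsilon Q^2 R.
\]
Strong approximation gives $Y = \Gamma_0(R) \backslash (\bH \times U/K(N))$. The map $(z',k) \mapsto (z',k\xi_0)$ is a finite covering of orbifolds $Y \to Y_\Omega$. The function $F$ descends to $Y_\Omega$ by (\ref{slash}), and its pullback to $Y$ is $\sum |w|^2$, summed over an orthonormal basis of $W_{\xi_0}$. We apply Proposition \ref{energy} to each of these at most $\tau(N)$ vectors. For non-negative $u \in C_0^\infty(Y_\Omega)$ this gives
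\begin{equation}
\label{descend}
\int_{Y_\Omega} uF \ll N^\epsilon \int_{Y_\Omega} u + N^\epsilon Q R^{1/2} \Big( \int_{Y_\Omega} |\nabla u|^2 \Big)^{1/2}.
\end{equation}

Let $\kappa \ge 0$ be a translate of a fixed smooth function on $\bH$, chosen to equal $1$ on the ball of radius $1/2$ about $z$ and to vanish outside the ball of radius $1$. We take
\[
u(z',\xi) = \sum_{\gamma \in \Gamma} \kappa(\gamma z') 1_C(\gamma\xi).
\]
Unfolding gives $\int u \ll Q$. Together with the mean value inequality for the holomorphic functions $w^\flat$, it also gives
\[
\int_{Y_\Omega} uF = \sum_{\xi \in C} \int_\bH \kappa \, F(\cdot,\xi) \gg \sum_{\xi \in C} F(z,\xi).
\]
Unfolding one factor of $|\nabla u|^2$ gives
\begin{equation}
\label{returns}
\int_{Y_\Omega} |\nabla u|^2 \ll \sum_{\substack{\gamma \in \Gamma \\ \dist(\gamma z,z) \le 2}} |C \cap \gamma C|.
\end{equation}

It remains to show that the right hand side of (\ref{returns}) is $O(N^\epsilon(Q+y))$. If $\im z_0 \le 3$ it has $O(1)$ terms, each at most $Q$. Suppose that $\im z_0 > 3$. An element of $PSL_2(\Z)$ that is not a translation sends $z_0$ to a point of imaginary part at most $1/\im z_0$, and so moves it a distance greater than $2$. Only the elements $\gamma = 1+mZ$ with $|m| \ll y$ can therefore occur. By Lemma \ref{count}(i), their contribution is
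\[
\ll Q + Q^\epsilon \sum_{0 < |m| \ll y} (m,Q) \ll Q + Q^\epsilon y. \qedhere
\]
\end{proof}

\begin{lemma}
\label{count}
Let $C$ be a hyperbola, and let $Z = [a,b,c,-a]$ satisfy (\ref{primitive}).
\begin{enumerate}[(i)]
\item For $m \neq 0$, we have $|C \cap (1+mZ)C| \ll Q^\epsilon (m,Q)$.
\item For $L > 0$, the number of $\xi \in C$ such that $-\xi(Z)$ is congruent modulo $Q$ to an integer in $[1,L]$ is $O(Q^\epsilon (LQ)^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}

We write the elements of $C$ as $\xi = (0,r,\Delta r^{-1})$. We shall use the fact that a unit has at most four square roots modulo a prime power.

(i) Let $\gamma = 1+mZ$. If $\gamma^{-1}\xi \in C$, then $\xi(\gamma \diag(1,0) \gamma^{-1}) = 0$. We have
\[
\gamma \diag(1,0) \gamma^{-1} = [\, *, -mb_m, mc_m, * \,], \qquad b_m = b(1+ma), \quad c_m = c(1-ma).
\]
The condition therefore reads
\begin{equation}
\label{quad}
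b_m r^2 \equiv \Delta c_m \pmod{Q/(m,Q)}.
\end{equation}
We claim that $(b_m,c_m) \mid 2$. Suppose that $p^i$ divides both, with $i \ge 1$. If $p \mid a$ then $p \mid (b,c)$, which is impossible. So $p \nmid a$, and $p \nmid bc$ by (\ref{primitive}). Then $p^i$ divides both $1+ma$ and $1-ma$, which proves the claim.

Now let $p^k$ exactly divide $Q/(m,Q)$. If (\ref{quad}) is soluble, then $p^i = (b_m,p^k)$ divides $c_m$, and so $p^i \le 2$. The congruence determines $r^2$ modulo $p^{k-i}$, so it has at most $8$ unit solutions modulo $p^k$. Multiplying over $p$ and lifting to residues modulo $Q$ gives (i).

(ii) By Cauchy--Schwarz, it suffices to show that there are $O(Q^{1+\epsilon})$ pairs $\xi_1,\xi_2 \in C$ with $\xi_1(Z) = \xi_2(Z)$. This equation is equivalent to
\[
(r_1 - r_2)(b r_1 r_2 - \Delta c) \equiv 0 \pmod Q,
\]
and we may assume that $Q = p^k$. Let $p^i = (r_1-r_2,p^k)$. There are at most $p^k$ pairs with $i = k$. If $i < k$, then $p^{k-i} \mid br_1r_2 - \Delta c$, and as $(b,c) = 1$ both $b$ and $c$ are units. Put $l = \min(i,k-i)$. We have $br_1^2 \equiv \Delta c \pmod{p^l}$, which leaves at most $4p^{k-l}$ choices for $r_1$. Each of them determines $r_2$ modulo $p^{k-l}$. The total number of pairs is thus at most $4(k+1)p^k$.
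\end{proof}

\subsection{Additive twists}

We now prove Corollary \ref{wilton}. Write $f(z) = \rho \sum \lambda(n) n^{1/2} e(nz)$. By the Rankin--Selberg method, $|\rho|^{-2}$ is an absolute constant times the residue of $\sum \lambda(n)^2 n^{-s}$ at $s=1$. This is $O(N^\epsilon)$, by the standard upper bound for $L(1,\Pi,\mathrm{Ad})$. For $x' \le x$ we have
\begin{align*}
\sum_{n \le x'} \lambda(n) n^{1/2} e^{-2\pi n/x} e(n\alpha) & = \rho^{-1} \int_0^1 f(\alpha+t+i/x) \sum_{n \le x'} e(-nt) \, dt \\
& \ll N^\epsilon \| \phi \|_\infty \, x \log 2x.
\end{align*}
Partial summation and Theorem \ref{main} give the required bound for the sum over $x/2 < n \le x$, and we add the dyadic ranges. \qed

\section{Proof of Proposition \ref{energy}}

Let $\nu$ be the probability measure on $X(\C)$ that is proportional to the pullback of the Fubini--Study form under $j$. Its density with respect to $dm$ is
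\[
\frac{\im(z)^2 |j'(z)|^2}{3(1+|j(z)|^2)^2},
\]
which is bounded by an absolute constant. We call a function on $X(\C)$ \emph{symmetric} if it is real and invariant under complex conjugation. We shall deduce the Proposition from the following two lemmas.

\begin{lemma}
\label{index}
Let $B/\Q$ be an abelian variety with a symmetric ample line bundle $\Theta$. Let $\psi : X \to B$ be a non-constant morphism over $\Q$ that sends every cusp to $0$. Let $\mu$ be the probability measure on $X(\C)$ proportional to the pullback of the translation invariant curvature form of $\Theta$. For every smooth symmetric function $u$, we have
\begin{equation}
\label{indexeq}
\Big( \int u \, d\mu - \int u \, d\nu \Big)^2 \le \frac16 \| \nabla u \|_2^2 \int \log(1+|j|^2) \, d\mu.
\end{equation}
\end{lemma}

\begin{proof}

Give $\Theta$ the metric of \S\ref{adelic}(\ref{NT}), and let $\ov L = \psi^* \ov\Theta$. Let $\ov M = j^* \ov{\cO(1)}$, where $\cO(1)$ has the standard metric at the finite places and the Fubini--Study metric at infinity. Then $M$ has degree $\delta$, and it has a section $s$ whose divisor is supported on the cusps, with
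\[
\| s \|_p = \max(1,|j|_p)^{-1}, \qquad \| s \|_\infty = (1+|j|^2)^{-1/2}.
\]
We compute $\ov L \cdot \ov M$ using \S\ref{adelic}(\ref{mahler}). The cusps have height zero for $\ov L$. At a prime $p$, the function $\log \| s \|_p$ vanishes outside the open set $\{ |j|_p > 1 \}$, and $c_1(\ov L)_p$ vanishes on this set by Lemma \ref{flat} below. Hence
\[
\ov L \cdot \ov M = \frac{\deg L}{2} I, \qquad \text{where} \quad I = \int \log(1+|j|^2) \, d\mu.
\]

Let $\ov D = \ov L/\deg L - \ov M/\delta$, which has degree zero. By \S\ref{adelic}(\ref{nef}) we have $\ov L^2 \ge 0$ and $\ov M^2 \ge 0$, so that $\ov D^2 \ge -I/\delta$. For any $t \in \R$, facts (\ref{hodge}) and (\ref{arch}) of \S\ref{adelic} now give
\[
0 \ge (\ov D + \ov\cO(tu))^2 \ge -\frac{I}{\delta} + 2t \Big( \int u \, d\mu - \int u \, d\nu \Big) - \frac{\delta t^2}{6} \| \nabla u \|_2^2.
\]
This polynomial in $t$ must have non-positive discriminant, which is (\ref{indexeq}).
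\end{proof}

\begin{lemma}
\label{height}
For $w \in V$ we have $\int_Y |w|^2 \log(1+|j|^2) \, dm \ll N^\epsilon \| w \|_2^2$.
\end{lemma}

\begin{proof}

Let $E(\cdot,s)$ be the Eisenstein series for $SL_2(\Z)$, pulled back to $Y$. We have $\log(1+|j|^2) \ll E(\cdot,1+\epsilon)$, since the left hand side is $O(\im z)$ on the standard fundamental domain. The Whittaker function of $w$ is the product of the standard weight two function at infinity, the normalised spherical functions at $p \nmid N$, and a function $\mathcal W$ on $\prod_{p \mid N} GL_2(\Q_p)$. For real $s > 1$, unfolding gives
\begin{equation}
\label{RS}
\int_Y |w|^2 E(\cdot,s) \, dm = c_0 (4\pi)^{-s} \Gamma(s+1) D(s) J(s),
\end{equation}
where $c_0 > 0$ is independent of $s$, and
\[
D(s) = \sum_{(n,N)=1} \frac{\lambda(n)^2}{n^s}, \qquad J(s) = \iint |\mathcal W(\diag(t,1)k)|^2 |t|^{s-1} d^\times t \, dk.
\]
Here $t \in \prod_{p \mid N} \Q_p^\times$ and $k \in \prod_{p \mid N} GL_2(\Z_p)$. Since $K(N)$ is normal in $GL_2(\widehat\Z)$, the integrand vanishes unless $Nt$ is integral. Hence $|t| \le N$ on its support, and $J(1+\epsilon) \le N^\epsilon J(s)$ for $1 < s \le 1+\epsilon$.

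The Ramanujan bound gives $D(1+\epsilon) \ll 1$. The residue of $D(s)$ at $s=1$ is $L(1,\Pi,\mathrm{Ad})/\zeta(2)$, up to Euler factors at $p \mid N$ whose product lies between $N^{-\epsilon}$ and $N^\epsilon$ for large $N$. This residue is $\gg N^{-\epsilon}$ by Hoffstein and Lockhart \cite{HL}, together with Siegel's theorem in the CM case. We multiply (\ref{RS}) by $s-1$ and let $s \to 1$. As $E(\cdot,s)$ has residue $3/\pi$, this gives $c_0 J(1+\epsilon) \ll N^{\epsilon} \| w \|_2^2$. The Lemma follows from (\ref{RS}) with $s = 1+\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]

Let $P = \mathrm{Pic}^0(X/\Q)$. Over $\ov\Q$ this is the product of the Jacobians of the components of $X$. The cusp $\infty$ is defined over $\Q(\zeta_N)$, so its Galois orbit meets each component once. Using these base points, we obtain an Abel--Jacobi map $\iota : X \to P$ over $\Q$. It identifies the holomorphic differentials on $P(\C)$ with $\cS$. Pulling back the Poincar\'e bundle along the graph of the principal polarisation gives a symmetric ample line bundle $\Theta$ on $P$ over $\Q$. Its invariant curvature form is a positive multiple of $i\sum_l \eta_l \wedge \ov\eta_l$, where the $\eta_l$ correspond to an orthonormal basis $w_l$ of $\cS$.

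Let $\cH$ be the ring of operators on $\cS$ generated by the double cosets $K(N)gK(N)$, for all $g \in GL_2(\A_f)$. These come from correspondences on $X$ defined over $\Q$. Every $T \in \cH$ is therefore the action on differentials of an endomorphism of $P$ over $\Q$, which we also denote by $T$.

Let $T_1,T_2 \in \cH \otimes \Q$ be not both zero. By the Manin--Drinfeld theorem \cite{Dr}, $\iota$ sends the cusps to torsion points. For a sufficiently divisible $n$, we may thus apply Lemma \ref{index} to $\psi = (nT_1\iota, nT_2\iota) : X \to P \times P$ and the bundle $\Theta \boxtimes \Theta$. We find that (\ref{indexeq}) holds for the probability measure $\mu$ proportional to
\begin{equation}
\label{muT}
\sum_l \big( |T_1 w_l|^2 + |T_2 w_l|^2 \big) \, dm.
\end{equation}
Both sides of (\ref{indexeq}) depend continuously on $(T_1,T_2)$, so the inequality also holds for nonzero pairs in $\cH \otimes \R$.

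By multiplicity one, $\cS$ is an orthogonal sum of pairwise non-isomorphic simple $\cH \otimes \C$-modules, one of which is $V$. By the density theorem, the orthogonal projection of $\cS$ onto $\C w$ is therefore equal to $T_1 + iT_2$ for some $T_1,T_2 \in \cH \otimes \R$. Let $v \mapsto v^*$ be the conjugation on the second factor of $\cS = H^0(X,\Omega^1) \otimes \C$. It commutes with $\cH \otimes \R$, and $|v^*|$ is the composite of $|v|$ with complex conjugation on $X(\C)$. In particular it is anti-unitary, and $T_1 - iT_2$ is the orthogonal projection onto $\C w^*$. By the parallelogram law, the measure (\ref{muT}) for this pair is
\[
\mu = \tfrac12 (|w|^2 + |w^*|^2) \, dm.
\]
As $|j|$ is symmetric, Lemma \ref{height} gives $\int \log(1+|j|^2) \, d\mu \ll N^\epsilon$.

Finally, let $u \in C_0^\infty(Y)$ be non-negative, and let $\tilde u$ be the sum of $u$ and its composite with complex conjugation. Applying (\ref{indexeq}) to $\tilde u$ gives
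\[
\int_Y u |w|^2 dm \le \int \tilde u \, d\mu \ll \int \tilde u \, d\nu + N^\epsilon \| \nabla \tilde u \|_2 \ll \| u \|_1 + N^\epsilon \| \nabla u \|_2. \qedhere
\]
\end{proof}

It remains to prove the local statement used in Lemma \ref{index}. It holds at every prime, including those dividing $N$.

\begin{lemma}
\label{flat}
In the setting of Lemma \ref{index}, the measure $c_1(\psi^*\ov\Theta)_p$ vanishes on $\{ |j|_p > 1 \}$ for every prime $p$.
\end{lemma}

\begin{proof}

We view $X$ as a curve over $\Q(\zeta_N)$, and fix a place above $p$. Let $\mathcal X$ be the normalisation in $X$ of the projective $j$-line over $\Z[\zeta_N]$. By Katz and Mazur \cite[Theorem 10.9.1]{KM}, the reduced locus $j = \infty$ in $\mathcal X$ is a disjoint union of sections, and $\mathcal X$ is smooth along them. The set $\{ |j|_p > 1 \}$ is the union of the residue discs of these sections. Let $\mathcal B$ be the N\'eron model of $B$ over $\Z[\zeta_N]$. The N\'eron mapping property extends $\psi$ to the smooth locus of $\mathcal X$, and the extension takes the cuspidal sections to the zero section. Hence $\psi$ maps $\{ |j|_p > 1 \}$ into the residue class $B_0$ of the origin. This is an open polydisc, and it is stable under multiplication by $2$.

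By \S\ref{adelic}(\ref{mahler}), it suffices to find a nowhere vanishing section of $\Theta$ of constant norm on $B_0$. Extend $\Theta$ to a line bundle on the regular scheme $\mathcal B$, and let $\theta$ generate it on an affine neighbourhood of the origin of the special fibre. The points that reduce into this neighbourhood form a compact affinoid containing $B_0$, on which $\theta$ has no zero. So $g = \log \| \theta \|$ is bounded on $B_0$.

The isometry $[2]^*\Theta \simeq \Theta^{\otimes 4}$ takes $[2]^*\theta$ to $\theta^{\otimes 4}$ times an invertible analytic function on $B_0$. An invertible analytic function on an open polydisc has constant absolute value. We therefore have $g(2x) = 4g(x) + c$ on $B_0$, for some constant $c$. The bounded function $g + c/3$ is multiplied by $4$ under $x \mapsto 2x$, so it is zero. Thus $\| \theta \|$ is constant on $B_0$.
\end{proof}

\begin{thebibliography}{KNS}

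\bibitem[AU]{AU} A. Abbes, E. Ullmo, \emph{Comparaison des m\'etriques d'Arakelov et de Poincar\'e sur $X_0(N)$}, Duke Math. J. 80 (1995).

\bibitem[BD]{BD} J. Balakrishnan, N. Dogra, \emph{Quadratic Chabauty and rational points I: $p$-adic heights}, Duke Math. J. 167 (2018).

\bibitem[BH]{BH} V. Blomer, R. Holowinsky, \emph{Bounding sup-norms of cusp forms of large level}, Invent. Math. 179 (2010).

\bibitem[CG]{CG} Y. Canzani, J. Galkowski, \emph{Eigenfunction concentration via geodesic beams}, J. Reine Angew. Math. 775 (2021).

\bibitem[Ca]{Ca} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. 201 (1973).

\bibitem[CL]{CL} A. Chambert-Loir, \emph{Heights and measures on analytic spaces. A survey of recent results, and some remarks}, London Math. Soc. Lecture Note Ser. 384 (2011).

\bibitem[CLT]{CLT} A. Chambert-Loir, A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).

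\bibitem[Dr]{Dr} V. Drinfeld, \emph{Two theorems on modular curves}, Funct. Anal. Appl. 7 (1973).

\bibitem[Fa]{Fa} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem[HT]{HT} G. Harcos, N. Templier, \emph{On the sup-norm of Maass cusp forms of large level. III}, Math. Ann. 356 (2013).

\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).

\bibitem[Hr]{Hr} P. Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. 107 (1985).

\bibitem[HNS]{HNS} Y. Hu, P. Nelson, A. Saha, \emph{Some analytic aspects of automorphic forms on $GL(2)$ of minimal type}, Comment. Math. Helv. 94 (2019).

\bibitem[HS]{HS} Y. Hu, A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II: newforms and subconvexity}, Compos. Math. 156 (2020); arXiv:1905.06295.

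\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton, 1985.

\bibitem[KNS]{KNS} I. Khayutin, P. Nelson, R. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, Forum Math. Pi 12 (2024); arXiv:2207.12351.

\bibitem[Ma]{Ma} S. Marshall, \emph{Local bounds for $L^p$ norms of Maass forms in the level aspect}, Algebra Number Theory 10 (2016); arXiv:1502.01006.

\bibitem[Ne]{Ne} P. Nelson, \emph{Microlocal lifts and quantum unique ergodicity on $GL_2(\Q_p)$}, Algebra Number Theory 12 (2018).

\bibitem[Sa]{Sa} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory 11 (2017); arXiv:1509.07489.

\bibitem[SUZ]{SUZ} L. Szpiro, E. Ullmo, S.-W. Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. 127 (1997).

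\bibitem[YZ]{YZ} X. Yuan, S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\bibitem[Zh1]{Zh1} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\bibitem[Zh2]{Zh2} S.-W. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
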